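# The congruence subgroup property for $\mathrm{SL}_2$ in degree two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a number field and $S$ a finite set of places containing the archimedean ones. We show that, if $|S|\ge 3$, then $\mathrm{SL}_2(F)$ acts trivially on the second cohomology, with torsion coefficients, of the tower of congruence subgroups of $\mathrm{SL}_2(\mathcal O_S)$. We deduce the vanishing conjecture of Calegari and Geraghty for $\mathrm{GL}_2$ over every number field with three archimedean places, and we determine $\dim H^2(\Gamma(\mathfrak n),\mathbf F_p)$ up to a bounded error. The proof rests on an analogue in degree two of Manin's theorem that modular symbols generate homology. This analogue holds as soon as $|S|\ge2$, and so applies to Hilbert modular surfaces.

## Introduction

Serre's solution of the congruence subgroup problem for $\mathrm{SL}_2$ implies that the adelic group acts trivially on the $H^1$ of the congruence tower. The vanishing conjectures for the torsion cohomology of arithmetic groups lead one to expect the same in every degree below the rank. We prove it in degree $2$, over any number field. No Shimura variety is available in this generality, and the proof goes through modular symbols instead.

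### 0.1. The cohomology of the congruence tower

#### 0.1.1. The adelic action

Let $F$ be a number field of degree $d$ and signature $(r_1,r_2)$, with ring of integers $\mathcal O$. Let $S$ be a finite set of places containing the archimedean ones, $\mathcal O_S$ the ring of $S$-integers, and $\mathbf A^S$ the ring of adeles away from $S$. Write $\Gamma(\mathfrak n)\subset \mathrm{SL}_2(\mathcal O_S)$ for the principal congruence subgroup of level $\mathfrak n$. For an abelian group $M$, put
$$\mathcal H^i_S(M)=\varinjlim_{\mathfrak n}H^i(\Gamma(\mathfrak n),M).$$
The group $\mathrm{SL}_2(F)$ acts on it by conjugation. By strong approximation, this extends to a smooth action of $\mathrm{SL}_2(\mathbf A^S)$.

**Theorem 0.1.** *If $|S|\ge3$ and $M$ is a torsion group, then $\mathrm{SL}_2(\mathbf A^S)$ acts trivially on $\mathcal H^2_S(M)$.*

**Remark 0.2.** (i) Concretely, a central extension of a congruence subgroup by a finite group and its conjugate by an element of $\mathrm{SL}_2(F)$ become isomorphic on some congruence subgroup.

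(ii) The corresponding statement for $\mathcal H^1_S$ holds for $|S|\geq 2$, by Serre [Se]. In degree $2$ the hypothesis $|S|\ge3$ cannot be weakened, since the $H^2$ of Hilbert modular surfaces contains cusp forms.

(iii) With rational coefficients, the cohomology is described by automorphic forms [Ha], [BFG]. With torsion coefficients, Calegari and Emerton [CE] prove a triviality statement for $\mathrm{SL}_n$ when $n$ is large compared with the degree. For $\mathrm{SL}_2$, Hutchinson [Hu] computes $H_2(\mathrm{SL}_2(\mathcal O_S),\mathbf Z)$ when $S$ is sufficiently large; see also [APRV].

#### 0.1.2. The vanishing conjecture

Let $\mathbb G=\mathrm{GL}_2$, let $\mathbb B$ be its upper triangular subgroup, and fix a prime $p$. A *level* is a compact open subgroup $K=\prod K_{\mathfrak r}$ of $\mathbb G(\mathbf A^S)$. For a finite-dimensional smooth $\mathbf F_p$-representation $V$ of $K$, put
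$$H^i(K,V)=H^i\big(\mathbb G(F),\mathrm{Ind}_K^{\mathbb G(\mathbf A^S)}V\big),$$
with no support condition in the induction. Replacing $\mathbb G(F)$ by $\mathbb B(F)$ gives the *boundary cohomology*.

If $S$ is the set of archimedean places and $K$ is small, then $H^i(K,V)$ is the cohomology of the locally symmetric space $Y_K$. This is an orientable manifold of dimension $2q_0+l_0$, where $q_0=r_1+r_2$ and $l_0=d-1$.

Let $\mathbf T$ be the algebra generated by the usual Hecke operators $T_{\mathfrak r}$ and the central operators $Z_{\mathfrak r}^{\pm1}$. Here $\mathfrak r$ avoids a finite set containing $S$, the divisors of $6p$, and the primes where $(K,V)$ is ramified. Put
$$\mathcal E_{\mathfrak r}=T_{\mathfrak r}^2Z_{\mathfrak r}^{-1}-(N\mathfrak r+1)^2 .$$
We call a maximal ideal $\mathfrak m$ of $\mathbf T$ *non-Eisenstein* if some $\mathcal E_{\mathfrak r}$ is not in $\mathfrak m$ and the boundary cohomology vanishes at $\mathfrak m$.

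**Corollary 0.3.** (i) *If $|S|\ge3$ and $i\le2$, every $\mathcal E_{\mathfrak r}$ is nilpotent on $H^i(K,V)$.*

(ii) *If $r_1+r_2=3$ and $\mathfrak m$ is non-Eisenstein, then $H^i(Y_K,V)_{\mathfrak m}=0$ for $i\notin[q_0,q_0+l_0]$.*

**Remark 0.4.** (i) An ideal $\mathfrak m$ attached to an absolutely irreducible Galois representation $\bar\rho$ is non-Eisenstein. Indeed, the eigensystems of the boundary are sums of two characters ([Ha], [NT]). If all the $\mathcal E_{\mathfrak r}$ were in $\mathfrak m$, every element of $\bar\rho(G_{F(\mu_p)})$ would have equal eigenvalues, and $\bar\rho$ would be reducible.

Thus (ii) proves the vanishing conjecture of [CG, Conj. B] and [Em, Conj. 3.3] for $\mathrm{GL}_2$ over these fields, without assuming that Galois representations exist. The case $r_1+r_2\le 2$ follows from Serre's theorem.

(ii) For totally real $F$, Dimitrov [Di] and then Caraiani and Tamiozzo [CT] proved vanishing in all degrees below the middle one. The latter assume that $p$ is odd and that $\bar\rho$ has non-solvable image. Pan [Pa] restricts the Lie algebra action on the rational completed cohomology in the same range. These proofs use the algebraic geometry of Hilbert modular varieties, so they do not apply when $F$ has a complex place. We need no hypothesis on $p$, on $\bar\rho$ or on the signature, but our method does not reach degree $3$.

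#### 0.1.3. Growth of cohomology

**Corollary 0.5.** *If $|S|\ge3$, then, as $\mathfrak n$ varies,*
$$\dim H^2(\Gamma(\mathfrak n),\mathbf F_p)=\#\{\mathfrak r\mid\mathfrak n\ :\ N\mathfrak r^2\equiv1 \bmod p\}+O(1).$$

For comparison, the sublinear bounds of [ABFG] concern degrees below the rational rank, which is $1$ here.

### 0.2. Modular symbols in degree two

Let $\mathrm{St}$ be the group of divisors of degree $0$ on $\mathbf P^1(F)$, and write $\{r,s\}=(s)-(r)$. For a congruence subgroup $\Gamma$ of $\mathrm{SL}_2(F)$ or $\mathbb G(F)$, put
$$H^2_c(\Gamma)=\mathrm{Ext}^1_\Gamma(\mathrm{St},\mathbf F_p)=H^1(\Gamma,\mathrm{Hom}(\mathrm{St},\mathbf F_p)).$$
This group maps to $H^2(\Gamma,\mathbf F_p)$. If $\gamma\mapsto c_\gamma$ is a cocycle representing $c\in H^2_c(\Gamma)$, and $\gamma$ fixes two points $r\ne s$, then $c_\gamma(\{r,s\})$ depends only on $c$. We call these numbers the *periods* of $c$.

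Geometrically, a period is the value of $c$ on the cylinder swept out by a geodesic from $r$ to $s$ as it slides to its image under $\gamma$. For real quadratic $F$, these are the cycles on which one integrates Hilbert modular forms to obtain twisted $L$-values.

**Theorem 0.6.** *Suppose $|S|\ge2$. A class in $\mathcal H^2_S(\mathbf F_p)$ is fixed by $\mathrm{SL}_2(\mathbf A^S)$ in each of the following cases:*

(i) *it comes from a class in $H^2_c(\Gamma)$ whose periods all vanish;*

(ii) *it is fixed by $\mathrm{SL}_2(F_{\mathfrak r})$ for one prime $\mathfrak r\notin S$.*

Write $H^2_c(K)$ for the adelic version of $H^2_c(\Gamma)$ (§1.3).

**Corollary 0.7.** *If $|S|\ge2$ and $\mathfrak m$ is non-Eisenstein, a class in $H^2_c(K)_{\mathfrak m}$ is determined by its periods. Dually, the cylinders above span the non-Eisenstein second homology mod $p$.*

**Remark 0.8.** (i) In degree $1$, generation by modular symbols is due to Manin [Ma], and Ash and Stevens [AS] used it to prove the non-vanishing of $L$-values mod $p$. In degree $2$ and characteristic $0$, the counterpart of Corollary 0.7 is Rohrlich's analytic non-vanishing theorem [Ro]. Part (ii) of Theorem 0.6 is Ihara's lemma in degree $2$; see [CV] for degree $1$.

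(ii) The proofs have three ingredients.

- A class without periods is a $2$-cocycle on triangles in $\mathbf P^1(F)$, as in scissors congruence theory [DS]. For a unit $\xi$ close to $1$, the affine map with multiplier $-\xi$ sending $-1$ to $1$ behaves like a reflection. Varying $\xi$ moves its centre $\mathfrak q$-adically. Comparing two such reflections controls the effect of a translation on the cocycle, evaluated on a triangle in nearly harmonic position (Proposition 2.5). The use of units congruent to $1$ modulo a prescribed ideal goes back to [Se].
- A count of lattice points shows that these triangles suffice to fill all relations (Lemma 2.8).
- If there are two independent units, the norm relation for modular symbols [MT], applied at auxiliary primes of Taylor–Wiles type, forces enough periods to vanish (Proposition 3.1 and Lemma 3.3).

### 0.3. What is done where

Section 1 sets up the adelic formalism. Section 2 treats classes without periods, at one prime. Section 3 studies periods when $|S|\ge3$. Section 4 proves Theorems 0.1 and 0.6, and Section 5 deduces the corollaries.

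## 1. Preliminaries

In this section we fix notation and express the cohomology of the tower in terms of $\mathbb G(F)$.

### 1.1. Notation and standard facts

We write $\mathcal H^i_S=\mathcal H^i_S(\mathbf F_p)$. Let $\mathbb T\subset\mathbb G$ be the diagonal torus, and put
$$u(y)=\begin{pmatrix}1&y\\0&1\end{pmatrix},\qquad u^-(y)=\begin{pmatrix}1&0\\y&1\end{pmatrix},\qquad t(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix}.$$
The principal level $\mathfrak n$ is denoted $K(\mathfrak n)$. An upper index $\mathfrak q$ denotes the component away from $\mathfrak q$. We use the following facts.

**(A)** Congruence subgroups are finitely presented and have finitely generated homology in each degree [BS]. They have finitely many orbits on $\mathbf P^1(F)$, and $\mathbb G(F)\backslash\mathbb G(\mathbf A^S)/K$ is finite.

**(B)** Every subgroup of finite index of $\mathcal O_S^\times$ contains the group $\mathcal O_S^\times(\mathfrak n)$ of units $\equiv1 \bmod\mathfrak n$, for some $\mathfrak n$ (Chevalley [Ch]).

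**(C)** If $|S|\ge2$, the congruence kernel $C$ of $\mathrm{SL}_2$ is finite and central (Serre [Se]). Hence $\mathcal H^1_S=\mathrm{Hom}(C,\mathbf F_p)$ is finite, with trivial action.

**(D)** The group $\mathrm{SL}_2(F_{\mathfrak q})$ is perfect, so an extension of trivial modules is trivial. A vector of a smooth $\mathbf F_p$-representation which is killed by $(u(e)-1)^2$ for all $e\in F_{\mathfrak q}$ is fixed. Indeed $u(pe)-1=(u(e)-1)^p$, and an open subgroup containing all the $u(e)$ is the whole group.

### 1.2. The adelic tower

We describe cohomology, with or without compact support, by means of $\mathbb G(F)$ acting on adelic functions, as in [CW, §4].

Let $X_K=\mathbb G(\mathbf A^S)/K$, and let $\Gamma_x\subset\mathbb G(F)$ be the stabilizer of $x\in X_K$. Put
$$H^i(K)=H^i(\mathbb G(F),\mathbf F_p^{X_K}),\qquad \mathbf H^i=\varinjlim_KH^i(K).$$
The group $\mathbb G(\mathbf A^S)$ acts on $\mathbf H^i$ by right translation. A class $c\in H^i(K)$ has components $c_x\in H^i(\Gamma_x,\mathbf F_p)$. By Shapiro's lemma, these identify $H^i(K)$ with the sum of the $H^i(\Gamma_x,\mathbf F_p)$ over $\mathbb G(F)\backslash X_K$. Let $\bar c\in\mathcal H^i_S$ be the image of the component at $x=K$. Then $\overline{g\cdot c}$ is the image of $c_{gK}$.

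**Lemma 1.1.** (i) *The map $c\mapsto\bar c$ from $\mathbf H^i$ to $\mathcal H^i_S$ is surjective and $\mathrm{SL}_2(\mathbf A^S)$-equivariant.*

(ii) *If $\overline{g\cdot c}$ is fixed by $\mathrm{SL}_2(\mathbf A^S)$ for every $g\in\mathbb G(\mathbf A^S)$, then so is $c\in\mathbf H^i$.*

*Proof.* By (B), the groups $\Gamma(\mathfrak n)\times\mathcal O_S^\times(\mathfrak n)$ are cofinal among the congruence subgroups of $\mathbb G(F)$: divide a matrix by a square root of its determinant. Again by (B), the cohomology of the second factor dies in the limit in positive degree. Hence $\varinjlim_K H^i(\mathbb G(F)\cap K,\mathbf F_p)=\mathcal H^i_S$. This gives surjectivity. It also shows that a class whose components all die in $\mathcal H^i_S$ is zero in $\mathbf H^i$.

For $g\in\mathrm{SL}_2(F)$, the class $c_{gK}$ is the conjugate of $c_K$ by $g$, so equivariance follows from strong approximation. For (ii), use $\overline{g(h-1)c}=(ghg^{-1}-1)\,\overline{gc}$ for $h\in\mathrm{SL}_2(\mathbf A^S)$. ∎

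### 1.3. Compact support and periods

Put $H^2_c(K)=\mathrm{Ext}^1_{\mathbb G(F)}(\mathrm{St},\mathbf F_p^{X_K})$. It is the sum of the $H^2_c(\Gamma_x)$ over $\mathbb G(F)\backslash X_K$, and there is an exact sequence
$$H^1(\mathbb B(F),\mathbf F_p^{X_K})\to H^2_c(K)\to H^2(K)\to H^2(\mathbb B(F),\mathbf F_p^{X_K}).\tag{1.2}$$

**Lemma 1.3.** *The group $H^2_c(K)$ is finite. Every element of $\mathcal H^2_S$ is the image $\bar c$ of some $c\in H^2_c(K)$, for some $K$.*

*Proof.* The outer terms of (1.2) are finite sums of cohomology groups of stabilizers of pairs $(x,r)\in X_K\times\mathbf P^1(F)$. Such a stabilizer is an extension of a subgroup $D$ of finite index in $(\mathcal O_S^\times)^2$ by a subgroup $U\subset F$ commensurable with $\mathcal O_S$. Together with (A), this gives finiteness.

For $K$ small, $D$ is torsion-free. By (B), passing to a small normal subgroup of $K$ replaces $D$ and $U$ by subgroups of $D^p$ and $pU$. The mod $p$ homology of a torsion-free abelian group is the exterior algebra on its reduction mod $p$. So restriction is zero on the three terms of total degree $2$ in the Hochschild–Serre spectral sequence. Three such steps kill the last term of (1.2), and Lemma 1.1 concludes. ∎

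Let $\gamma\mapsto c_\gamma\in\mathrm{Hom}(\mathrm{St},\mathbf F_p^{X_K})$ represent $c\in H^2_c(K)$. If $\gamma$ fixes $x$, $r$ and $s$, put
$$\mathrm{per}_c(x,r,s)(\gamma)=c_\gamma(\{r,s\})(x).$$
This is a homomorphism in $\gamma$. Inner automorphisms act trivially on cohomology, so
$$\mathrm{per}_c(gx,gr,gs)(g\gamma g^{-1})=\mathrm{per}_c(x,r,s)(\gamma)\qquad(g\in\mathbb G(F)).\tag{1.4}$$
If $\gamma$ fixes $r$ and $s$, and the orbit $\Omega$ of $x$ under $\gamma$ has $n$ elements, the cocycle relation gives
$$\sum_{x'\in\Omega}c_\gamma(\{r,s\})(x')=\mathrm{per}_c(x,r,s)(\gamma^n).\tag{1.5}$$

## 2. Classes without periods

In this section we show that the vanishing of periods implies invariance at a prime where there are enough units.

Fix $\mathfrak q\notin S$, with residue characteristic $\ell$ and normalized valuation $v$. The cases $\ell=2$ and $\ell=p$ are allowed. We put $v(\infty)=-\infty$, and we also write $\mathfrak q^n$ for $\mathfrak q^n\mathcal O_{\mathfrak q}$.

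**Definition 2.1.** The prime $\mathfrak q$ is *$S$-open* if the closure of $\mathcal O_S^\times$ in $\mathcal O_{\mathfrak q}^\times$ is open.

A class $c\in H^2_c(K)$ is *$\mathfrak q$-null* if there is a neighbourhood $\mathcal N$ of $\infty$ in $\mathbf P^1(F_{\mathfrak q})$ such that $\mathrm{per}_c(gK,r,s)=0$ whenever $g_{\mathfrak q}^{-1}r$ and $g_{\mathfrak q}^{-1}s$ lie in $\mathcal N$.

**Theorem 2.2.** *If $\mathfrak q$ is $S$-open and $c$ is $\mathfrak q$-null, then $\bar c$ is fixed by $\mathrm{SL}_2(F_{\mathfrak q})$.*

The proof occupies the rest of the section. By (D), it suffices to fix $e\in F_{\mathfrak q}$ and to prove that $(u(e)-1)^2\bar c=0$.

Shrinking $K$ and $\mathcal N$, we may assume that $K=K(\mathfrak n\mathfrak q^k)$, with $\mathfrak n$ prime to $\mathfrak q$ and $k>v(2)$, and that $\mathcal N=\{\rho: v(\rho)\le-k\}$. This set is stable under $K_{\mathfrak q}$. For $x=gK$, put $P_x=\mathbf P^1(F)\cap g_{\mathfrak q}\mathcal N$.

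### 2.1. A cocycle on triangles

For a connected graph $Y$ there is an exact sequence $0\to Z_1(Y)\to C_1(Y)\to C_0(Y)\to\mathbf Z\to0$. If a group $\Gamma$ acts on $Y$, it gives a map
$$\mathrm{Hom}_\Gamma(Z_1(Y),\mathbf F_p)\to H^2(\Gamma,\mathbf F_p),$$
which is compatible with restriction and with equivariant chain maps. We regard a subset of $\mathbf P^1(F)$ as a complete graph.

**Lemma 2.3.** *There are homomorphisms $\Phi_x:Z_1(P_x)\to\mathbf F_p$, for $x\in X_K$, such that $\Phi_{\gamma x}\circ\gamma=\Phi_x$ for all $\gamma\in\mathbb G(F)$, and such that $\Phi_x$ represents the image of $c_x$ in $H^2(\Gamma_x,\mathbf F_p)$.*

*Proof.* It suffices to treat one $x$ in each orbit. An element of $\Gamma_x$ has trace $\equiv2\bmod\mathfrak q^k$. Its trace is therefore non-zero, so it reverses no edge. By Shapiro's lemma, $\mathrm{Ext}^1_{\Gamma_x}(C_1(P_x),\mathbf F_p)$ is the product, over the orbits of edges, of the groups of homomorphisms from the stabilizer to $\mathbf F_p$. The pull-back of $c_x$ to this product is given by periods, so it is zero.

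Hence the pull-back of $c_x$ to $C_1(P_x)/Z_1(P_x)\subset\mathrm{St}$ comes from $\mathrm{Hom}_{\Gamma_x}(Z_1(P_x),\mathbf F_p)$. ∎

We write $\Phi_x(y,r,s)$ for the value of $\Phi_x$ on the boundary of the triangle $(y,r,s)$.

### 2.2. Deforming a reflection

Fix $j\ge k$ with $v(e/2)>-j$. We shall use repeatedly that, for $\kappa\in\mathbb G(F_{\mathfrak q})$,
$$\kappa\equiv1\bmod\mathfrak q^{k+2j}\ \text{ and }\ v(\eta)\ge-j\quad\Longrightarrow\quad \kappa\,u(\eta)K_{\mathfrak q}=u(\eta)K_{\mathfrak q}.\tag{2.4}$$

**Proposition 2.5.** *Let $a\ge k+2j$, and let $\mathfrak a$ be an ideal of $\mathcal O_S$ prime to $\mathfrak q$. Let $h\in\mathbb G(\mathbf A^S)$ and $\delta\in F_{\mathfrak q}^\times$. Assume that:*

(a) *the closure of $\mathcal O_S^\times(2\mathfrak a)$ in $\mathcal O_{\mathfrak q}^\times$ contains $1+2\mathfrak q^a$;*

(b) *$h_{\mathfrak q}$ is scalar, and $K(\mathfrak a)^{\mathfrak q}\subset hK^{\mathfrak q}h^{-1}$;*

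(c) *$v(\delta)\ge a+j$.*

*For $\zeta\in\mathfrak q^a$, put $x^+(\zeta)=h\,u(\zeta)t(\delta)K$, where $u(\zeta)t(\delta)$ is placed at $\mathfrak q$. Put $D^+(\zeta)=\Phi_{x^+(\zeta)}(\infty,-1,1)$. Then $D^+(\zeta+\delta e)-D^+(\zeta)$ does not depend on $\zeta\in\mathfrak q^a$.*

*Proof.* Let $w=t(-1)$ and $\sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, viewed in $\mathbb G(F)$. Put
$$x^-(\zeta)=w^{\mathfrak q}h\,u(\zeta)t(-\delta)K,\qquad D^-(\zeta)=\Phi_{x^-(\zeta)}(\infty,-1,1).$$
By (c), the points $\infty$ and $\pm1$ lie in $P_{x^\pm(\zeta)}$. So $D^+$ and $D^-$ are well defined, and they are locally constant.

*Step 1: two matrices.* Let $\xi\in\mathcal O_S^\times(2\mathfrak a)\cap(1+2\mathfrak q^a)$. Put $\mu=(1-\xi)/2$ and $z=\mu/(1-\mu)$. By (a), the resulting $z$ are dense in $\mathfrak q^a$. Consider
$$\beta=\begin{pmatrix}-\xi&2\mu\\0&1\end{pmatrix},\qquad\tau=\begin{pmatrix}\mu&1-\mu\\1-\mu&\mu\end{pmatrix}.$$
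Both have determinant $-\xi$, so they lie in $\mathbb G(\mathcal O_S)$. Modulo $\mathfrak a$, we have $\beta\equiv w$ and $\tau\equiv\sigma$.

The map $\beta$ fixes $\infty$ and $z$, and sends $-1$ to $1$. The map $\tau$ fixes $\pm1$, and sends $\infty$ to $z$. Moreover
$$\beta=u(z)\,t(-\xi)\,u(-z),\qquad \tau=u(z)\,L\,\sigma,\quad\text{where } L=(1-\mu)\begin{pmatrix}1-z^2&0\\z&1\end{pmatrix}.$$

*Step 2: their action on $X_K$.* Let $\eta\in F_{\mathfrak q}$ with $v(\eta)=-j$, and put $x^\pm=x^\pm(z\pm\delta\eta)$. The $\mathfrak q$-component of $x^\pm$ is $h_{\mathfrak q}u(z)t(\pm\delta)u(\eta)K_{\mathfrak q}$. We claim that
$$\beta x^\pm=x^\mp,\qquad \tau^{-1}x^\pm=\sigma x^\pm(\pm\delta\eta).$$
Away from $\mathfrak q$, this follows from (b) and the congruences modulo $\mathfrak a$. At $\mathfrak q$, it follows from (2.4), applied to $t(\xi)$ and to $t(\pm\delta)^{-1}L^{-1}t(\pm\delta)$. The latter matrix is $\equiv1\bmod\mathfrak q^a$ because $L$ is lower triangular and $\equiv 1\bmod \mathfrak q^a$.

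Note also that $z\in P_{x^\pm}$, because $u(-\eta)t(\pm\delta)^{-1}u(-z)$ sends $z$ to $-\eta\in\mathcal N$.

*Step 3: the tetrahedron.* For $x=x^+$ and for $x=x^-$, the boundary of $(\infty,z,-1,1)$ gives
$$\Phi_x(\infty,-1,1)-\Phi_x(z,-1,1)=\Phi_x(\infty,z,1)-\Phi_x(\infty,z,-1).$$
Equivariance under $\beta$ gives $\Phi_{x^\pm}(\infty,z,1)=\Phi_{x^\mp}(\infty,z,-1)$. So the two right-hand sides add up to $0$. Equivariance under $\tau$ gives
$$\Phi_{x^\pm}(z,-1,1)=\Phi_{\sigma x^\pm(\pm\delta\eta)}(\infty,-1,1),$$
which does not depend on $\xi$. Therefore
$$D^+(z+\delta\eta)+D^-(z-\delta\eta)=R(\eta),\tag{2.6}$$
where $R(\eta)$ is independent of $z$. By density, (2.6) holds for all $z\in\mathfrak q^a$.

Fix $\eta$ of valuation $-j$. Apply (2.6) to the pair $(\zeta-\delta\eta,\ \eta)$ and to the pair $(\zeta-\delta\eta+\delta e/2,\ \eta+e/2)$. The terms $D^-$ are the same in both. Subtracting gives $D^+(\zeta+\delta e)-D^+(\zeta)=R(\eta+e/2)-R(\eta)$. ∎

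### 2.3. Choosing the vertices

Hypothesis (a) requires that $\ell$ divide the exponent of $(\mathcal O_S/2\mathfrak a)^\times$ only to a small power. We now construct enough triangles for which this holds.

Let $m$ be a large integer and $b=\lfloor\sqrt m\rfloor$. The *forbidden* ideals of $\mathcal O$ are the primes $\mathfrak r$ with $N\mathfrak r\equiv1\bmod\ell^b$, and the ideals $\mathfrak r^b$ for primes $\mathfrak r\mid\ell$. A non-zero ideal is *good* if no forbidden ideal divides it.

For a non-zero $\mathbf v\in\mathcal O^2$, let $\mathfrak c(\mathbf v)$ be the ideal generated by its coordinates. For $\iota:F\to\mathbf C$, let $\|\mathbf v\|_\iota$ be the larger absolute value of its coordinates under $\iota$. The *size* of $\mathbf v$ is $\max_\iota\|\mathbf v\|_\iota$.

**Lemma 2.7.** *Fix $n\ge1$ and $C\ge1$, and let $m$ be large enough. Let $\mathbf y_0\in\mathcal O_{\mathfrak q}^2$ be primitive. Let $\mathbf v_1,\dots,\mathbf v_n\in\mathcal O^2$ have size at most $C^m$ and satisfy $v(\det(\mathbf y_0,\mathbf v_i))\le v(2)$.*

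*Then there is $\mathbf y\in\mathcal O^2$ of size at most $(C\,N\mathfrak q^2)^m$, congruent modulo $\mathfrak q^m$ to a unit multiple of $\mathbf y_0$, such that all the ideals $\det(\mathbf y,\mathbf v_i)\,\mathfrak c(\mathbf v_i)^{-1}$ are good. In particular $\mathfrak c(\mathbf y)$, which divides them, is good.*

*Proof.* Implied constants depend only on $F$, $\mathfrak q$, $n$ and $C$. We use the following bound. For a fractional ideal $\mathfrak b$ and positive numbers $R_\iota=R_{\bar\iota}$, the number of non-zero $\lambda\in\mathfrak b$ with all $|\iota\lambda|\le R_\iota$ is $\ll\Pi$, where $\Pi=\prod_\iota R_\iota/N\mathfrak b$. Indeed there is no such $\lambda$ if $\Pi<1$. Otherwise the region can be cut into $O(\Pi)$ pieces, each containing at most one element of $\mathfrak b$.

Put $Q=N\mathfrak q^m$ and $R=C^mQ^2$. Call $\mathbf y\in\mathcal O^2$ a *candidate* if it has size at most $R$ and satisfies the required congruence. The congruence defines a union of classes modulo $Q$, of density at least $1/(2Q)$. So there are $\gg R^{2d}/Q$ candidates.

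Fix $\mathbf v=\mathbf v_i$. Put $\mathfrak c=\mathfrak c(\mathbf v)$ and $H=\prod_\iota\|\mathbf v\|_\iota/N\mathfrak c\le C^{md}$. Let $\mathfrak d$ be a forbidden ideal. For a candidate $\mathbf y$, the number $\det(\mathbf y,\mathbf v)$ is non-zero, since its valuation is at most $v(2)$. It therefore takes $\ll R^dH/N\mathfrak d$ values in $\mathfrak{cd}$.

Two candidates with the same value differ by $\lambda\mathbf v$, where $\lambda\in\mathfrak q^{m-v(2)}\mathfrak c^{-1}$ and $|\iota\lambda|\le2R/\|\mathbf v\|_\iota$. So each value is taken $\ll1+R^d/(HQ)\ll R^d/(HQ)$ times.

Thus $\mathfrak d$ excludes $\ll R^{2d}/(Q\,N\mathfrak d)$ candidates, and it excludes none if $N\mathfrak d>(2RC^m)^d$. At most $d$ primes have a given norm. Hence the sum of $1/N\mathfrak d$ over the forbidden ideals below this bound is $\ll m\,\ell^{-b}$, which tends to $0$. ∎

Let $\Lambda=\mathrm{SL}_2(\mathcal O_S)$, and let $\mathcal C$ be the universal cover of the $2$-complex of a finite presentation of $\Lambda$. The group $\Lambda$ acts freely on its cells, with finitely many orbits. Let $\mathbf e_0=(-1,1)$, $\mathbf e_1=(1,1)$ and $\mathbf e_2=(1,0)$. These column vectors represent the points $-1$, $1$ and $\infty$.

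**Lemma 2.8.** *For $m$ large enough, there is a $\Gamma(\mathfrak q^m)$-equivariant map $\omega\mapsto\mathbf v_\omega$ from the cells of $\mathcal C$ to $\mathcal O_S^2$ such that:*

(i) *$\mathbf v_\omega$ is congruent modulo $\mathfrak q^m$ to a unit multiple of $\mathbf e_{\dim\omega}$;*

(ii) *if $\omega'$ lies in the boundary of $\omega$, then $\det(\mathbf v_\omega,\mathbf v_{\omega'})\mathcal O_S$ is generated by a product of two good ideals.*

*Proof.* Write each cell uniquely as $\gamma\omega_0$, with $\gamma\in\Lambda$ and $\omega_0$ in a fixed finite set. By induction on the dimension, we define $\mathbf v_{\gamma\omega_0}=\gamma\mathbf y$, where $\mathbf y\in\mathcal O^2$ has size $\exp(O(m))$ and $\mathfrak c(\mathbf y)$ is good. We make one choice of $\mathbf y$ for each pair $(\Gamma(\mathfrak q^m)\gamma,\omega_0)$, which gives equivariance. In each case we apply Lemma 2.7 with $\mathbf y_0=\gamma^{-1}\mathbf e_{\dim\omega_0}$.

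For a vertex, take $n=1$, and take for $\mathbf v_1$ a standard basis vector such that $\det(\mathbf y_0,\mathbf v_1)$ is a unit.

For an edge or a face, the boundary cells are $\omega'=\gamma\gamma'\omega_0'$, with $\gamma'$ in a fixed finite set. So $\gamma^{-1}\mathbf v_{\omega'}=\gamma'\mathbf y'$, where $\mathbf y'$ has already been chosen. Fix $\nu\in\mathcal O\cap\mathcal O_S^\times$ clearing the denominators of all the $\gamma'$, and take the vectors $\nu\gamma'\mathbf y'$ as the $\mathbf v_i$. The valuation hypothesis holds because the determinant of two distinct $\mathbf e_i$ is $\pm1$ or $\pm2$. Outside $S$, the ideal $\mathfrak c(\nu\gamma'\mathbf y')$ agrees with the good ideal $\mathfrak c(\mathbf y')$. This gives (ii). ∎

### 2.4. Proof of Theorem 2.2

Take $m$ large and put $a=m-v(2)\ge k+2j$. Choose $\lambda\in F_{\mathfrak q}^\times$ with $2v(\lambda)\ge a+j$. Put
$$g=\mathrm{diag}(\lambda,\lambda^{-1})\in\mathrm{SL}_2(F_{\mathfrak q}),\qquad x_i=g\,u(ie)K\quad(i=0,1,2).$$
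The set $Y=\{\rho\in\mathbf P^1(F):v(\rho)\le0\}$ lies in each $P_{x_i}$. It is stable under the congruence subgroup $\Gamma'=\Gamma(\mathfrak q^m)\cap\bigcap_i\Gamma_{x_i}$. By Lemmas 1.1 and 2.3,
$$\Phi'=\Phi_{x_0}-2\Phi_{x_1}+\Phi_{x_2}\in\mathrm{Hom}_{\Gamma'}(Z_1(Y),\mathbf F_p)$$
represents a class whose image in $\mathcal H^2_S$ is $g\,(u(e)-1)^2\bar c$.

Send each vertex $\omega$ of $\mathcal C$ to the point $[\mathbf v_\omega]\in Y$. Send each edge $\omega$ to the path of length two through $[\mathbf v_\omega]$ that joins the images of its ends. This defines a $\Gamma'$-equivariant chain map on the $1$-skeleton of $\mathcal C$.

Since $\mathcal C$ is simply connected, its $1$-cycles are generated by boundaries of faces. Each such boundary is sent to a signed sum of boundaries of triangles $(y,r,s)$, where $y$ comes from the face, $s$ from one of its edges, and $r$ from an end of that edge. It is therefore enough to prove that $\Phi'(y,r,s)=0$ for each such triangle.

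Let $\mathbf y,\mathbf r,\mathbf s$ be the corresponding vectors. Put $\mathbf r'=\det(\mathbf y,\mathbf s)\,\mathbf r$ and $\mathbf s'=\det(\mathbf r,\mathbf y)\,\mathbf s$, so that $\mathbf r'+\mathbf s'=\det(\mathbf r,\mathbf s)\,\mathbf y$. Let $A\in\mathrm M_2(\mathcal O_S)$ have columns $\mathbf r'+\mathbf s'$ and $\mathbf s'-\mathbf r'$. Then $A$ sends $(\infty,-1,1)$ to $(y,r,s)$, and
$$\det A=2\det(\mathbf y,\mathbf s)\det(\mathbf r,\mathbf y)\det(\mathbf r,\mathbf s).$$

The matrix $A$ is trilinear in $(\mathbf y,\mathbf r,\mathbf s)$, and it equals $-2$ at $(\mathbf e_2,\mathbf e_0,\mathbf e_1)$. By Lemma 2.8(i), it is therefore, at $\mathfrak q$, a scalar multiple of a matrix $\equiv1\bmod\mathfrak q^a$. So we can write
$$A_{\mathfrak q}^{-1}=\nu'\,u(\zeta)\,t(\theta)\,u^-(\kappa),\qquad \nu'\in F_{\mathfrak q}^\times,\quad \zeta,\ \theta-1,\ \kappa\in\mathfrak q^a .$$
We have $u^-(\kappa)t(\lambda^2)=t(\lambda^2)u^-(\kappa\lambda^2)$. Hence (2.4) gives
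$$A^{-1}x_i=h\,u(\zeta+i\delta e)\,t(\delta)K,\qquad\text{where } \delta=\theta\lambda^2,\quad h^{\mathfrak q}=(A^{-1})^{\mathfrak q},\quad h_{\mathfrak q}=\nu'/\lambda .$$

Let $\mathfrak a$ be the prime-to-$\mathfrak q$ part of $\mathfrak n\det A$. Hypotheses (b) and (c) of Proposition 2.5 hold by construction.

For (a), let $n_0$ be the exponent of $(\mathcal O_S/2\mathfrak a)^\times$. By Lemma 2.8(ii), $2\mathfrak a$ divides the product of $4\mathfrak n$ and six good ideals. The $\ell$-adic valuation of the exponent of $(\mathcal O/\mathfrak r^n)^\times$ is that of $N\mathfrak r-1$ if $\mathfrak r\nmid\ell$, and is at most $n$ if $\mathfrak r\mid\ell$. Hence $v(n_0)=O(\sqrt m)$, uniformly in the triangle. As $\mathfrak q$ is $S$-open, the closure of $(\mathcal O_S^\times)^{n_0}$ contains $1+n_0\mathfrak q^{k_0}$ for a constant $k_0$. So (a) holds when $m$ is large.

Proposition 2.5 now gives
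$$\Phi'(y,r,s)=D^+(\zeta)-2D^+(\zeta+\delta e)+D^+(\zeta+2\delta e)=0 .$$
This proves Theorem 2.2. ∎

## 3. Periods when there are two independent units

In this section $|S|\ge3$, so that $\mathcal O_S^\times$ has rank at least $2$. We show that every class becomes $\mathfrak q$-null after applying $u(e)-1$.

### 3.1. The norm relation

**Proposition 3.1.** *Suppose that $\mathfrak q\nmid p$, or that $S$ contains a finite place. For each $K$, there is an open subgroup $T_0\subset\mathbb T(F_{\mathfrak q})$ such that*
$$\mathrm{per}_c(tx,0,\infty)=\mathrm{per}_c(x,0,\infty)\quad\text{for all } c\in H^2_c(K),\ x\in X_K,\ t\in T_0 .$$

*Proof.* The point is that $T_0$ does not depend on $x$. Fix $x=gK$ and $\gamma\in\Theta=\mathbb T(F)\cap\Gamma_x$. For $t\in\mathbb T(\mathbf A^S)$, put $f_c(t)=\mathrm{per}_c(tx,0,\infty)(\gamma)$. By (1.4), $f_c$ is a function on the finite group
$$\Delta=\mathbb T(\mathbf A^S)\big/\mathbb T(F)\,\big(\mathbb T(\mathbf A^S)\cap gKg^{-1}\big).$$

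*Step 1: auxiliary primes.* Let $\alpha(\mathrm{diag}(y_1,y_2))=y_1/y_2$, and put $\epsilon=\alpha(\gamma)$. The group $\alpha(\Theta)$ has finite index in $\mathcal O_S^\times$. So it contains an element $\epsilon'$ of infinite order modulo $\epsilon^{\mathbf Z}$.

For $n$ large, $\epsilon'$ is not a $p^n$-th power in $E_1=F(\mu_{p^n},\epsilon^{1/p^n})$. Indeed, if it were, Kummer theory would make some $\epsilon'\epsilon^i$ a $p^n$-th power in $F(\mu_{p^n})$. By Sah's lemma, $H^1(F(\mu_{p^n})/F,\mu_{p^n})$ is killed by the number $w_F$ of roots of unity in $F$. So $\epsilon'^{\,w_F}$ would be a $p^n$-th power in $\mathcal O_S^\times/\epsilon^{\mathbf Z}$, which fails for large $n$.

Fix such an $n$ and put $E=E_1(\epsilon'^{\,1/p^n})$. Let $\mathcal R$ be the set of primes $\mathfrak r\notin S$, prime to $p$, such that $g_{\mathfrak r}\in K_{\mathfrak r}=\mathbb G(\mathcal O_{\mathfrak r})$, and such that $\mathfrak r$ splits completely in $E_1$ but not in $E$. Modulo $\mathfrak r\in\mathcal R$, the unit $\epsilon$ is a $p^n$-th power and $\epsilon'$ is not. Hence, in $(\mathcal O/\mathfrak r)^\times$, the image of $\epsilon^{\mathbf Z}$ has index divisible by $p$ in the image of $\alpha(\Theta)$.

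*Step 2: the Hecke operator.* Let $\mathfrak r\in\mathcal R$, with uniformizer $\varpi$. Then $f_{T_{\mathfrak r}c}(t)$ is the sum of $c_\gamma(\{0,\infty\})(tx')$ over the $N\mathfrak r+1$ Hecke neighbours $x'$ of $x$. Two of these are $t_1x$ and $t_2x$, where $t_1=\mathrm{diag}(\varpi,1)$ and $t_2=\mathrm{diag}(1,\varpi)$.

The other neighbours form a torsor under $(\mathcal O/\mathfrak r)^\times$, on which $\Theta$ acts through $\alpha$. By (1.5) and (1.4), all the $\gamma$-orbits within one $\Theta$-orbit contribute equally. By Step 1, their number is divisible by $p$. Therefore
$$f_{T_{\mathfrak r}c}(t)=f_c(t_1t)+f_c(t_2t),\qquad f_{Z_{\mathfrak r}c}(t)=f_c(t_1t_2t).\tag{3.2}$$

Let $W$ be the space of all the $f_c$, and let $h=\dim H^2_c(K)$. Since $t_1^2=t_1(t_1+t_2)-t_1t_2$, the space $W+t_1W$ is stable under $t_1$. Its dimension is at most $2h$. So $t_1^{N_0}$ fixes every $f_c$, where $N_0=|\mathrm{GL}_{2h}(\mathbf F_p)|$.

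*Step 3: class field theory.* The map $y\mapsto\mathrm{diag}(y,1)$ from ideles to $\Delta$ defines a finite abelian extension $F'/F$, with $\mathrm{Gal}(F'/F)\subset\Delta$. The places of $S$ split completely in $F'$, and $t_1$ is the Frobenius of $\mathfrak r$. By Chebotarev's theorem, the Frobenius elements of the primes in $\mathcal R$ cover a coset of $\mathrm{Gal}(F'/F'\cap E)$. So $f_c$ is invariant under the $N_0$-th powers in this subgroup.

If $\mathfrak q\nmid p$, then $E$ is unramified at $\mathfrak q$, so this subgroup contains the image of $\mathcal O_{\mathfrak q}^\times$. Put $N_1=1$.

If $S$ contains a finite place, then $F'\cap F(\mu_{p^\infty})$ lies in the decomposition field of that place, which is finite over $F$. Moreover, conjugation acts on $\mathrm{Gal}(E/F(\mu_{p^n}))$ by the cyclotomic character, so the image of this group in $\mathrm{Gal}(F'\cap E/F)$ is killed by $w_F$. Hence $\mathrm{Gal}(F'\cap E/F)$ is killed by an integer $N_1$ depending only on $F$, $S$ and $p$.

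In both cases, take for $T_0$ the group generated by the scalars in $K_{\mathfrak q}$ and by the $\mathrm{diag}(y^{N_0N_1},1)$ with $y\in\mathcal O_{\mathfrak q}^\times$. ∎

### 3.2. From tori to unipotents

**Lemma 3.3.** *Under the hypotheses of Proposition 3.1, the class $(u(e)-1)\,c$ is $\mathfrak q$-null, for all $c\in H^2_c(K)$ and $e\in F_{\mathfrak q}$.*

*Proof.* We must show that $\mathrm{per}_c(g\,u(e)K,r,s)=\mathrm{per}_c(gK,r,s)$ when $g_{\mathfrak q}^{-1}r$ and $g_{\mathfrak q}^{-1}s$ are close enough to $\infty$. By (1.4), we may assume that $(r,s)=(0,\infty)$. Write $g_{\mathfrak q}^{-1}\infty=1/y_1$ and $g_{\mathfrak q}^{-1}0=1/y_2$. The matrix
$$u'=1+e\begin{pmatrix}0&1\\-y_1y_2&y_1+y_2\end{pmatrix}$$
has eigenvalue $1+ey_i$ on the vector $(1,y_i)$. So $g_{\mathfrak q}u'g_{\mathfrak q}^{-1}=\mathrm{diag}(1+ey_1,1+ey_2)$.

If $y_1$ and $y_2$ are small in terms of $e$ and $K$, this diagonal matrix lies in $T_0$, and $u'\in u(e)K_{\mathfrak q}$. Then $g\,u(e)K\in T_0\,gK$, and Proposition 3.1 applies. ∎

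**Corollary 3.4.** *Suppose that $|S|\ge3$ and that $\mathfrak q$ is $S$-open. Suppose also that $\mathfrak q\nmid p$, or that $S$ contains a finite place. Then $\mathrm{SL}_2(F_{\mathfrak q})$ acts trivially on $\mathcal H^2_S$.*

*Proof.* By Lemma 1.3, any class has the form $\bar c$ with $c\in H^2_c(K)$. By Lemma 3.3 and Theorem 2.2, $(u(e)-1)\bar c$ is fixed for every $e$. Now apply (D). ∎

## 4. Proofs of the theorems

In this section we remove the conditions on $\mathfrak q$ by enlarging $S$.

### 4.1. Inverting a prime

**Lemma 4.1.** *Let $|S|\ge2$, and let $\mathfrak q\ne\mathfrak r$ be primes outside $S$. If $\mathrm{SL}_2(F_{\mathfrak q})$ acts trivially on $\mathcal H^2_{S\cup\{\mathfrak r\}}$, then it acts trivially on $(\mathcal H^2_S)^{\mathrm{SL}_2(F_{\mathfrak r})}$.*

*Proof.* By (D), the trivial $\mathrm{SL}_2(F_{\mathfrak q})$-modules form a Serre subcategory. We work in the quotient category.

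For a compact open subgroup $J\subset\mathrm{SL}_2(F_{\mathfrak r})$, put
$$\mathcal H^i(J)=\varinjlim_{K'} H^i(\mathrm{SL}_2(F)\cap JK',\mathbf F_p),$$
where $K'$ runs over the compact open subgroups of $\mathrm{SL}_2(\mathbf A^{S\cup\{\mathfrak r\}})$. Strong approximation and Hochschild–Serre give an equivariant spectral sequence $H^a(J,\mathcal H^b_S)\Rightarrow\mathcal H^{a+b}(J)$. By (C), the rows $b=0,1$ are trivial modules. So $\mathcal H^2(J)\cong(\mathcal H^2_S)^J$ in the quotient category.

Let $J_0$ and $J_1$ be the stabilizers of two adjacent vertices of the tree of $\mathrm{SL}_2(F_{\mathfrak r})$. Each group $\mathrm{SL}_2(F)\cap K'$ is dense in $\mathrm{SL}_2(F_{\mathfrak r})$, so an edge is a fundamental domain for its action on the tree. In the limit, the Mayer–Vietoris sequences give an exact sequence
$$\mathcal H^2_{S\cup\{\mathfrak r\}}\to\mathcal H^2(J_0)\oplus\mathcal H^2(J_1)\to\mathcal H^2(J_0\cap J_1).$$
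In the quotient category, the first term is zero, and the kernel of the second map is $(\mathcal H^2_S)^{J_0}\cap(\mathcal H^2_S)^{J_1}=(\mathcal H^2_S)^{\mathrm{SL}_2(F_{\mathfrak r})}$. ∎

### 4.2. Proof of Theorem 0.1

By (D), dévissage and passage to direct limits, we may assume that $M=\mathbf F_p$. Since the action is smooth, it suffices to treat each $\mathrm{SL}_2(F_{\mathfrak q})$.

Call a prime $\mathfrak r\notin S$ *simple* if $F_{\mathfrak r}=\mathbf Q_\ell$ with $\ell\ne p$. An infinite subgroup of $\mathbf Z_\ell^\times$ has open closure. So Corollary 3.4 proves the result at simple primes, for every $S$ with $|S|\ge3$.

Now let $\mathfrak q\notin S$ be arbitrary. The group $\mathcal O_{\mathfrak q}^\times$ has a finite set of topological generators, and any elements close enough to these also generate. By Dirichlet's theorem for ray classes, we may choose such elements to be generators of simple primes $\mathfrak r_1,\dots,\mathfrak r_n\ne\mathfrak q$, with $n\geq1$. Put $S_i=S\cup\{\mathfrak r_1,\dots,\mathfrak r_i\}$.

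The prime $\mathfrak q$ is $S_n$-open, and $S_n$ contains a finite place. By Corollary 3.4, $\mathrm{SL}_2(F_{\mathfrak q})$ acts trivially on $\mathcal H^2_{S_n}$. Since $\mathfrak r_{i+1}$ is simple, $\mathrm{SL}_2(F_{\mathfrak r_{i+1}})$ fixes all of $\mathcal H^2_{S_i}$. Lemma 4.1 and descending induction on $i$ show that $\mathrm{SL}_2(F_{\mathfrak q})$ acts trivially on $\mathcal H^2_S$. ∎

### 4.3. Proof of Theorem 0.6

Part (ii) follows from Lemma 4.1 and from Theorem 0.1 for $S\cup\{\mathfrak r\}$.

For (i), restrict the class to a small $\Gamma(\mathfrak n)$. Pull it back to $\Gamma(\mathfrak n)\times\mathcal O_S^\times(\mathfrak n)$, which contains $\mathbb G(F)\cap K$ for some $K$, and extend it by zero on the other components. We obtain a class $c\in H^2_c(K)$ with the same image in $\mathcal H^2_S$, whose periods all vanish. Since $|S|\ge2$, a simple prime $\mathfrak r$ is $S$-open. By Theorem 2.2, $\bar c$ is fixed by $\mathrm{SL}_2(F_{\mathfrak r})$, and (ii) applies. ∎

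## 5. Consequences at finite level

In this section we descend from the tower to a fixed level.

### 5.1. Hecke operators

**Proposition 5.1.** (i) *If $|S|\ge3$, then $\mathcal E_{\mathfrak r}^3$ kills $H^i(K,V)$ for $i\le2$.*

(ii) *If $|S|\ge2$ and the periods of $c\in H^2_c(K)$ vanish, then $\mathcal E_{\mathfrak r}^3$ kills the image of $c$ in $H^2(K)$.*

*Proof.* Let $J=\mathrm{SL}_2(\mathcal O_{\mathfrak r})$, and write $J\,\mathrm{diag}(\varpi,\varpi^{-1})\,J=\bigsqcup h_iJ$. There are $N\mathfrak r^2+N\mathfrak r$ cosets, and $T_{\mathfrak r}^2Z_{\mathfrak r}^{-1}=\sum h_i+N\mathfrak r+1$. Hence
$$\mathcal E_{\mathfrak r}=\sum_i(h_i-1).$$
This formula defines $\mathcal E_{\mathfrak r}$ on $J$-invariant vectors, and it commutes with $K$.

Let $\mathbf H^b(J)$ be the limit of the $H^b(K')$ over the levels $K'\supset J$ which are normal in $K$. There are spectral sequences
$$H^a(J,\mathbf H^b)\Rightarrow\mathbf H^{a+b}(J),\qquad H^a(K/J,\mathbf H^b(J)\otimes V)\Rightarrow H^{a+b}(K,V),$$
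and $\mathcal E_{\mathfrak r}$ acts on the second one.

By (C) and Lemma 1.1(ii), $\mathrm{SL}_2(\mathbf A^S)$ acts trivially on $\mathbf H^0$ and $\mathbf H^1$. Since $\mathfrak r\nmid6p$, the group $\mathrm{SL}_2(\mathcal O/\mathfrak r)$ is perfect with trivial Schur multiplier, and so $H^1(J,\mathbf F_p)=H^2(J,\mathbf F_p)=0$. The first spectral sequence then shows that $\mathbf H^b(J)$ injects into $\mathbf H^b$ for $b\le2$. Thus $\mathcal E_{\mathfrak r}$ kills $\mathbf H^0(J)$, $\mathbf H^1(J)$, and every element of $\mathbf H^2(J)$ whose image in $\mathbf H^2$ is fixed.

By Lemma 1.1(ii) and Theorem 0.1, all of $\mathbf H^2$ is fixed in case (i). By Lemma 1.1(ii) and Theorem 0.6, the image of $c$ is fixed in case (ii). The second spectral sequence concludes. ∎

*Proof of Corollaries 0.3 and 0.7.* Part (i) of Corollary 0.3 is Proposition 5.1(i), and it gives (ii) for $i<q_0=3$.

Let $i>q_0+l_0$. Since $\mathfrak m$ is non-Eisenstein, $H^i(Y_K,V)_{\mathfrak m}=H^i_c(Y_K,V)_{\mathfrak m}$. The group $H^i_c(Y_K,V)$ is dual to the cohomology of $V^\vee$ in a degree at most $2$. The correspondence $\sum h_i$ is symmetric, and it preserves orientations because it is realized by elements of $\mathrm{SL}_2(F)$. So $\mathcal E_{\mathfrak r}$ is its own transpose, and it is nilpotent on $H^i_c(Y_K,V)$. This proves (ii).

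Corollary 0.7 follows from Proposition 5.1(ii), since (1.2) gives $H^2_c(K)_{\mathfrak m}=H^2(K)_{\mathfrak m}$. ∎

### 5.2. Proof of Corollary 0.5

All coefficients are $\mathbf F_p$. Let $\overline\Gamma(\mathfrak n)$ be the closure of $\Gamma(\mathfrak n)$ in $\mathrm{SL}_2(\mathbf A^S)$. Consider the spectral sequence
$$E_2^{a,b}=H^a(\overline\Gamma(\mathfrak n),\mathcal H^b_S)\Rightarrow H^{a+b}(\Gamma(\mathfrak n)).$$
By Theorem 0.1, $E_2^{0,2}=\mathcal H^2_S$ for every $\mathfrak n$.

Only the primes dividing $6p$ contribute to $H^a(\overline\Gamma(\mathfrak n))$ for $a\le2$. At such a prime, a deep principal congruence subgroup is either uniform pro-$p$ or of order prime to $p$. Together with (C), this bounds $\dim E_2^{a,b}$ for $a\le2$ and $b\le1$, independently of $\mathfrak n$.

So, up to spaces of bounded dimension, $H^2(\Gamma(\mathfrak n))$ is the kernel of the differential $d_3:\mathcal H^2_S\to H^3(\overline\Gamma(\mathfrak n))$. For $\mathfrak n=1$, this map has finite kernel and cokernel, by (A). Since $d_3$ commutes with restriction,
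$$\dim H^2(\Gamma(\mathfrak n))=\dim\ker\big(H^3(\overline\Gamma(1))\to H^3(\overline\Gamma(\mathfrak n))\big)+O(1).$$

By the Künneth formula, $H^3(\overline\Gamma(1))$ is the direct sum of a finite group and of the groups $H^3(\mathrm{SL}_2(\mathcal O/\mathfrak r))$, for $\mathfrak r\notin S$ prime to $6p$. Such a group has dimension $1$ if $p\mid N\mathfrak r^2-1$, and is zero otherwise. Restriction kills the summands with $\mathfrak r\mid\mathfrak n$, and is injective on the sum of the others. ∎

## References

[ABFG] M. Abért, N. Bergeron, M. Frączyk, D. Gaboriau, *On homology torsion growth*, J. Eur. Math. Soc. 27 (2025).

[APRV] P. H. Amorim, I. V. Picinini, B. R. Ramos, T. Verissimo, *The Schur multiplier of $\mathrm{SL}_2$ and Dedekind zeta-functions over $S$-integers*, arXiv:2609.28677.

[AS] A. Ash, G. Stevens, *Modular forms in characteristic $\ell$ and special values of their $L$-functions*, Duke Math. J. 53 (1986).

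[BFG] D. Blasius, J. Franke, F. Grunewald, *Cohomology of $S$-arithmetic subgroups in the number field case*, Invent. Math. 116 (1994).

[BS] A. Borel, J.-P. Serre, *Cohomologie d'immeubles et de groupes $S$-arithmétiques*, Topology 15 (1976).

[CE] F. Calegari, M. Emerton, *Homological stability for completed homology*, Math. Ann. 364 (2016).

[CG] F. Calegari, D. Geraghty, *Modularity lifting beyond the Taylor–Wiles method*, Invent. Math. 211 (2018).

[CV] F. Calegari, A. Venkatesh, *A torsion Jacquet–Langlands correspondence*, Astérisque 409 (2019).

[CT] A. Caraiani, M. Tamiozzo, *On the étale cohomology of Hilbert modular varieties with torsion coefficients*, Compos. Math. 159 (2023).

[Ch] C. Chevalley, *Deux théorèmes d'arithmétique*, J. Math. Soc. Japan 3 (1951).

[CW] P. Colmez, S. Wang, *Une factorisation de la cohomologie complétée et du système de Beilinson-Kato*, arXiv:2104.09200.

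[Di] M. Dimitrov, *On Ihara's lemma for Hilbert modular varieties*, Compos. Math. 145 (2009).

[DS] J. Dupont, C.-H. Sah, *Scissors congruences II*, J. Pure Appl. Algebra 25 (1982).

[Em] M. Emerton, *Completed cohomology and the $p$-adic Langlands program*, Proc. ICM Seoul (2014).

[Ha] G. Harder, *Eisenstein cohomology of arithmetic groups. The case $\mathrm{GL}_2$*, Invent. Math. 89 (1987).

[Hu] K. Hutchinson, *The second homology of $\mathrm{SL}_2$ of $S$-integers*, J. Number Theory 159 (2016).

[Ma] Yu. Manin, *Parabolic points and zeta functions of modular curves*, Izv. Akad. Nauk SSSR 36 (1972).

[MT] B. Mazur, J. Tate, *Refined conjectures of the "Birch and Swinnerton-Dyer type"*, Duke Math. J. 54 (1987).

[NT] J. Newton, J. Thorne, *Torsion Galois representations over CM fields and Hecke algebras in the derived category*, Forum Math. Sigma 4 (2016).

[Pa] L. Pan, *Completed cohomology of Hilbert modular varieties below middle degree*, arXiv:2609.27310.

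[Ro] D. Rohrlich, *Nonvanishing of $L$-functions for $\mathrm{GL}(2)$*, Invent. Math. 97 (1989).

[Se] J.-P. Serre, *Le problème des groupes de congruence pour $\mathrm{SL}_2$*, Ann. of Math. 92 (1970).
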